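# The Pokrovsky–Talapov law for the XY height function throughout the massive phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be the surface tension of the height function dual to the XY model on $\mathbb Z^2$, and let $\tau$ be the directional mass of the XY model. For every $\beta<\beta_{\rm BKT}$ we prove that
$$f(s)=f(0)+\tau(s)+\frac{\pi^2}{6}\kappa(s/|s|)\,|s|^3+o(|s|^3)\qquad(s\to0\text{ in }\mathbb R^2),$$
where $\kappa>0$ is the curvature of the Wulff shape of $\tau$. Durand and Lammers had obtained the linear term along the axes, with an $O(s^2)$ error. As a consequence we identify the facet of the equilibrium crystal, together with the exponent $3/2$ and its amplitude at the facet edge.

## 1. Introduction

### Setting

Let $\langle\cdot\rangle_V$ be the XY model on $V\subset\mathbb Z^2$, with free boundary conditions and weight $\exp(\beta\sum_{xy}\operatorname{Re}\sigma_x\bar\sigma_y)$. Put $G(x)=\langle\sigma_0\bar\sigma_x\rangle_{\mathbb Z^2}$. Since $G(x+y)\ge G(x)G(y)$ [EL], the limit
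$$\tau(x)=-\lim_{k\to\infty}k^{-1}\log G(kx)$$
extends to a seminorm on $\mathbb R^2$ with the lattice symmetries, and $G\le e^{-\tau}$. The *mass* $m=\tau(e_1)$ is positive exactly when $\beta<\beta_{\rm BKT}$. Symmetry and convexity give $\tau(x)\ge m|x|_\infty$. The *Wulff shape* is
$$W=\{t\in\mathbb R^2:\ t\cdot x\le\tau(x)\text{ for all }x\}.$$

The dual model consists of integer functions $h$ on the faces of $\mathbb Z^2$. For $s\in\mathbb R^2$, let
$$Z_n^s=\sum_h\prod_{e\subset[-n,n]^2}I_{\nabla_eh}(\beta),\qquad f(s)=-\lim_{n\to\infty}(2n)^{-2}\log Z_n^s .$$
Here $I_k$ is the modified Bessel function, $\nabla_eh$ is the height difference across the edge $e$, and $h(F)=\lfloor s\cdot F\rfloor$ for face centres $F$ outside $[-n,n]^2$. The limit exists, and the *surface tension* $f$ is finite and convex [Sh]. It has the lattice symmetries.

### Previous results

The best previous result for this model is due to Durand and Lammers [DL]: with a universal constant $c$,
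$$ms\le f(se_1)-f(0)\le ms+cs^2/2\qquad(0<s<10^{-3}).\tag{1.1}$$

When $m>0$, Gruber–Mullins [GM] and Pokrovsky–Talapov [PT] predict that the steps of the surface behave as free fermions, so that the correction is cubic. Akutsu, Akutsu and Yamamoto [AAY] predicted a universal formula for its coefficient.

The Pokrovsky–Talapov law is known for exactly solvable models. Giuliani, Mastropietro, Renzi and Toninelli [GMRT] recently proved it for weakly interacting dimers at the boundary of a frozen phase. For the three-dimensional Ising interface at low temperature, Miracle-Solé [Mi] identified the linear term and the facet.

### New results

**Theorem 1.** *Let $0<\beta<\beta_{\rm BKT}$.*

*(i) The curve $\partial W$ is real-analytic and has strictly positive curvature.*

*(ii) Let $\kappa(\mathbf u)$ be its curvature at the point with outer unit normal $\mathbf u$. As $s\to0$ in $\mathbb R^2$, uniformly in the direction,*
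$$f(s)=f(0)+\tau(s)+\frac{\pi^2}{6}\,\kappa(s/|s|)\,|s|^3+o(|s|^3).$$

In particular $f(se_1)-f(0)-ms\sim\frac{\pi^2}6\kappa(e_1)s^3$ as $s\downarrow 0$, which sharpens both sides of (1.1). The quantity $1/\kappa$ is the step stiffness, so the coefficient is the one predicted in [AAY].

The equilibrium crystal shape is described by $f^*(p)=\sup_s\,[p\cdot s-f(s)+f(0)]$.

**Corollary 2.** *For $0<\beta<\beta_{\rm BKT}$, the facet $\{f^*=0\}$ equals $W$. If $p\in\partial W$ has outer unit normal $\mathbf u$, then*
$$f^*(p+\delta\mathbf u)\sim\frac{2\sqrt2}{3\pi\sqrt{\kappa(\mathbf u)}}\;\delta^{3/2}\qquad(\delta\downarrow0).$$

The range of $\beta$ is optimal. The complex translation bound of McBryan–Spencer [MS] gives
$$f(se_1)-f(0)\ge\sup_y[ys-\beta(\cosh y-1)]\sim s^2/(2\beta),$$
so the order $s^2$ in (1.1) is already sharp when $m=0$. Unlike the error in (1.1), ours is not claimed to be uniform in $\beta$.

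### Method

We use the Brydges–Fröhlich–Spencer walk [BFS], in the exploration form of Lammers [La]. Section 3 shows that one step of the surface is an exact renewal process with a Brownian limit. This follows the Ornstein–Zernike strategy of [CC, CIV, OV]; here Ginibre's inequality makes the renewal weights positive.

Section 4 compares $N$ steps with non-colliding Brownian motions; see [D] for a related result on FK interfaces. We cut small slits in the lattice to record the height, and then separate the steps by the FKG argument of [DL]. Section 5 passes to a positive density of steps.

From now on $m>0$ and $\gamma=\pi^2/6$. Constants $c,C>0$ may depend on $\beta$ and change from line to line.

## 2. Walks and heights

Row $k$ is $\mathbb Z\times\{k\}$. A finite multiset $B$ of vertices is identified with its multiplicity function. We write $B!=\prod_xB(x)!$ and $t\cdot B=\sum_xB(x)\,t\cdot x$, and $B^\uparrow,B^\downarrow$ for the translates of $B$ by $\pm e_2$.

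Write $\sigma^q=\prod_x\sigma_x^{q_x}$ for integer $q$. Ginibre's inequality [Gi] says that, for nonnegative couplings,
$$\langle\sigma^q\rangle\ge0,\qquad \operatorname{Cov}(\operatorname{Re}\sigma^q,\operatorname{Re}\sigma^{q'})\ge0.$$
Hence every $\langle\sigma^q\rangle$ is nondecreasing in the couplings.

### 2.1 The walk expansion

An *environment* is a function $r:\mathbb Z^2\to[0,1]$, for now of finite support. A set $V$ is identified with $1_V$. Let $\langle\cdot\rangle_r$ be the XY model with couplings $\beta\sqrt{r_xr_y}$. Define
$$Z^q(r)=\sum_{\mathbf n:\ \operatorname{div}\mathbf n=q}\ \prod_{(x,y)}\frac{(\beta r_x/2)^{\mathbf n_{xy}}}{\mathbf n_{xy}!},\qquad Z(r)=Z^0(r).$$
The sum is over *currents*, which put $\mathbf n_{xy}\ge0$ arrows on each directed edge. The divergence is outflow minus inflow. If $r>0$ on the support of $q$, expanding the XY weight gives
$$Z^q(r)/Z(r)=\langle\sigma^q\rangle_r\prod_xr_x^{q_x/2}.\tag{2.1}$$

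A *walk* $\omega$ is a nearest-neighbour path with a mark on each step. The marks of the successive steps out of $x$ must decrease and lie in $(0,r_x)$. Let $S(\omega)$ be the set of vertices from which $\omega$ takes a step. Let $r^\omega$ be obtained from $r$ by replacing $r_x$, for $x\in S(\omega)$, with the last mark used at $x$. On walks with $k$ steps, set
$$w_r(\omega)=Z(r^\omega)/Z(r),\qquad \nu_r(d\omega)=w_r(\omega)\,(\beta/2)^k\,d(\text{marks}).$$
Concatenation obeys the chain rule $\nu_r(d\omega\,d\omega')=\nu_r(d\omega)\,\nu_{r^\omega}(d\omega')$. The same formula defines $\nu_r$ on tuples of walks.

Give the arrows out of each $x$ independent uniform marks in $(0,r_x)$. If $q_x>0$, removing the arrow out of $x$ with the largest mark gives
$$Z^q(r)=\frac\beta2\sum_{y\sim x}\int_0^{r_x}Z^{q-\delta_x+\delta_y}(r\text{ with }r_x\text{ set to }\xi)\,d\xi.$$
Let $q_a>0$, and let $U\not\ni a$ contain $\{q<0\}$. Every current is finite, so iterating yields
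$$\frac{Z^q(r)}{Z(r)}=\int\nu_r(d\omega)\,\frac{Z^{q-\delta_a+\delta_z}(r^\omega)}{Z(r^\omega)}.\tag{2.2}$$
Here $\omega$ starts at $a$ and stops on first entering $U$, at $z$. This identity decomposes the current itself: given $\omega$, the remaining arrows form a current in the environment $r^\omega$.

For multisets $A=\{a_i\}$ and $B=\{b_j\}$ of equal size, we obtain the Gaussian inequality
$$\langle\sigma^{A-B}\rangle_r\le\operatorname{perm}\big[\langle\sigma_{a_i}\bar\sigma_{b_j}\rangle_r\big].\tag{2.3}$$
To prove it, cancel common points, assume by continuity that $r>0$ on $A\cup B$, and apply (2.2) with $U=B$. We have $r^\omega\le r$, with equality on $B$. By (2.1) and Ginibre's inequality, the integrand increases when $r^\omega$ is replaced by $r$. By (2.2), the walks ending at $z$ have mass at most $Z^{\delta_a-\delta_z}(r)/Z(r)$. Induction gives (2.3).

For directed edges $xy$ and $x'y'$, put
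$$\Delta(xy,x'y')=\langle\sigma_x\bar\sigma_y\sigma_{x'}\bar\sigma_{y'}\rangle_r-\langle\sigma_x\bar\sigma_y\rangle_r\langle\sigma_{x'}\bar\sigma_{y'}\rangle_r.$$
By (2.3), this is at most $G(x-y')G(x'-y)$. By Ginibre's inequality, $\Delta(xy,x'y')+\Delta(xy,y'x')\ge0$. Hence, uniformly in $r$,
$$|\Delta(xy,x'y')|\le Ce^{-c|x-x'|}.\tag{2.4}$$

**Lemma 3.** *If the environments $r',r''$ equal $1$ outside disjoint sets $S',S''$ respectively, then*
$$0\le\log\frac{Z(rr'r'')\,Z(r)}{Z(rr')\,Z(rr'')}\le C\sum_{x\in S',\,y\in S''}e^{-c|x-y|}.$$

*Proof.* For $x\ne y$, the mixed derivative of $\log Z$ in $\sqrt{r_x}$ and $\sqrt{r_y}$ equals
$$\beta1_{x\sim y}\langle\sigma_x\bar\sigma_y\rangle_r+\beta^2\sum_{x'\sim x,\,y'\sim y}\sqrt{r_{x'}r_{y'}}\operatorname{Cov}(\operatorname{Re}\sigma_x\bar\sigma_{x'},\operatorname{Re}\sigma_y\bar\sigma_{y'}).$$
It lies in $[0,Ce^{-c|x-y|}]$ by Ginibre's inequality and (2.4). Integrate. ∎

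Thus $w_r(\omega)$ increases when $r$ is lowered outside $S(\omega)$. In particular, for walks with disjoint sets $S$, the joint weight is at least the product of the weights.

**Lemma 4.** *In any environment, the walks from $x$ stopped at their first visit to $y$ have $\nu_r$-mass at most $CG(y-x)$.*

*Proof.* Assume $x\neq y$. Setting $r_y=0$ increases the mass. By (2.2) the mass is then $Z^{\delta_x-\delta_y}(r)/Z(r)$. Exactly one arrow enters $y$, so by (2.1) this is at most $\frac\beta2\sum_{y'\sim y}G(y'-x)\le CG(y-x)$. ∎

By the chain rule, Lemma 4 can be applied to successive portions of a walk, or to successive walks of a tuple.

For $r$ of infinite support, define $w_r$ as the decreasing limit along finite truncations. Both lemmas pass to the limit. So do the expansions of correlations used below, since by Lemma 4 the walks leaving a large box have uniformly small mass. We write $w,\nu$ when $r\equiv1$.

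For multisets $A$ in $V$ and $B$ outside $V$, both of size $N$, define
$$K_V(A,B)=Z^{A-B}(V)/Z(V).$$
By (2.2), this is the $\nu_V$-mass of the tuples of walks from $a_1,\dots,a_N$, stopped on leaving $V$, whose endpoints form $B$. If $V$ lies below row $n$, $B$ lies in row $n$ and $B^\downarrow\subset V$, then
$$K_V(A,B)=\frac{(\beta/2)^N}{B!}\langle\sigma^{A-B^\downarrow}\rangle_V.\tag{2.5}$$

We also need a multipoint form of the Lieb–Rivasseau inequality [Li, R]. For $A\subset U\subset V$ and $B\subset V\setminus U$,
$$\langle\sigma^{A-B}\rangle_V\le\sum_{E\subset V\setminus U}K_U(A,E)\,\langle\sigma^{E-B}\rangle_V,\tag{2.6}$$
where $E$ runs over multisets of size $N$. To prove it, run the $N$ walks in (2.2) until they leave $U$. Then use $w_V\le w_U$, and bound the remaining factor by (2.1) and Ginibre's inequality.

### 2.2 Splitting heights into layers

Let $V$ be a finite rectangle, possibly with some well-separated interior horizontal segments (*slits*) removed. Let $A$ lie in its bottom row and $B$ in its top row, with $|A|=|B|=N$.

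The net flow of a current with divergence $A-B$ is the gradient of a height function on the faces of $V$. The boundary height is $0$ on the left side and $N$ on the right side. Along the bottom and top, it counts the points of $A$ and $B$, respectively, to the left. Each slit lies in a single face, whose height is the net upward flux to the left of the slit. Summing over currents with given heights gives the weight $\prod_eI_{\nabla_eh}(\beta)$.

Let $\mathcal Z(\zeta)$ be the partition function with heights $\zeta$ prescribed on the boundary and on the slit faces. Since $k\mapsto I_k(\beta)$ is log-concave, the weight is log-supermodular. The four functions theorem [AD] therefore gives $\mathcal Z(\zeta)\mathcal Z(\zeta')\le\mathcal Z(\zeta\wedge\zeta')\mathcal Z(\zeta\vee\zeta')$. Taking $\zeta'$ equal to a constant $j\in\mathbb Z$, as in [DL, Section 4], we get
$$\frac{\mathcal Z(\zeta)}{\mathcal Z(0)}\le\frac{\mathcal Z(\zeta\wedge j)}{\mathcal Z(0)}\cdot\frac{\mathcal Z((\zeta-j)_+)}{\mathcal Z(0)}.\tag{2.7}$$

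## 3. One step

For $|\lambda|<m$, let $\mu=\mu(\lambda)>0$ be maximal such that $t=(\lambda,\mu)\in W$. All constants and limits below are uniform for $\lambda$ in a fixed compact interval $J\subset(-m,m)$.

A hat denotes multiplication by $e^{t\cdot(\text{displacement})}$. Thus $\hat G(x)=e^{t\cdot x}G(x)$ and $\hat K_V(A,B)=e^{t\cdot(B-A)}K_V(A,B)$, and similarly for $\hat\nu_r$. Put $G_n=\sum_{x_2=n}\hat G(x)$. By reflection, $G_{-n}=e^{-2\mu n}G_n$.

Let $\Sigma=\Sigma_n$ consist of rows $0,\dots,n-1$. An *$n$-bridge* is a walk from row $0$ to row $n$ with $S(\omega)\subset\Sigma_n$. Let $u_n$ and $g_n$ be the masses of the $n$-bridges from the origin under $\hat\nu$ and $\hat\nu_\Sigma$ respectively, with $u_0=1$. Let $P_n$ and $P_n^\Sigma$ be the normalised measures. Let $N_j$ be the number of vertices of $S(\omega)$ in row $j$.

**Lemma 5.** *For all $n\geq 1$, the numbers $u_n,g_n,G_n$ lie in $[c,C]$. Also $E_nN_j\le C$ and $E_n^\Sigma N_j\le C$ for all $j$.*

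*Proof.* For small $\varepsilon>0$, the point $t-\varepsilon e_2$ stays in a compact subset of the interior of $W$. Hence $G_n\le C_\varepsilon e^{\varepsilon n}$ for $n\ge0$.

Lemma 4 gives $G_{n+k}\le CG_nG_k$. If $CG_n<1$ for some $n$, then $G_k$ would decay exponentially, and $t+\varepsilon e_2$ would lie in $W$ for small $\varepsilon$. So $G_n\ge c$.

By Lemmas 3 and 4, $u_n\le g_n\le CG_n$ and $u_{n+k}\ge u_nu_k$. As $G_n$ grows subexponentially, this forces $u_n\le1$.

Apply (2.6) once from each end. For $y$ in row $n+1$, this gives
$$G(y)\le\frac{\beta^2}4\sum_{x'_2=1,\ x_2=n}G(x'-e_2)\,\langle\sigma_{x'}\bar\sigma_x\rangle_{\Sigma_n+e_2}\,G(y-x-e_2).\tag{3.1}$$
Hence $G_{n+1}\le Cg_n$ by (2.5).

Put $\Psi=\log(w_\Sigma/w)$ and $d_j=\min(j,n-j)$. Lemma 3, Lemma 4 and Jensen's inequality give, respectively,
$$0\le\Psi\le C\sum_jN_je^{-cd_j},\qquad E_n^\Sigma N_j\le C\frac{G_jG_{n-j}}{G_{n+1}},\qquad \frac{u_n}{g_n}\ge e^{-E_n^\Sigma\Psi}.\tag{3.2}$$

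Fix a small $\varepsilon<c/2$, with $c$ as in (3.2). Call $k$ a *record* if $G_je^{\varepsilon j}\le G_ke^{\varepsilon k}$ for all $0\le j\le k$. If $n+1$ is a record, then $E_n^\Sigma N_j\le Ce^{2\varepsilon d_j}$, so $E_n^\Sigma\Psi\le C$. It follows that
$$G_{n+1}\le Cg_n\le Cu_n\le C.$$
For arbitrary $n$, a maximiser $k$ of $G_ke^{\varepsilon k}$ over $[0,n]$ is a record, and $G_n\le G_k$. So $G_n\le C$ for all $n$. The remaining claims follow from (3.2) and Lemma 4. ∎

**Lemma 6.** *There is a probability measure $Q$ on bridges (with auxiliary decorations) whose diameter has an exponential tail, with the following property. Concatenate independent $Q$-distributed pieces. The probability that some piece ends in row $n$ is $u_n$, and given this event, the walk up to that point has law $P_n$.*

*Proof.* **Factorisation.** For an $n$-bridge, let $F_{ij}$ be $\log w$ computed after resetting $r^\omega$ to $1$ outside rows $i,\dots,j$. Set $F_{ij}=0$ if $j<i$. For $i<j$, let
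$$\phi_{ij}=F_{ij}-F_{i+1,j}-F_{i,j-1}+F_{i+1,j-1}.$$
Lemma 3 gives $0\le\phi_{ij}\le C_1N_je^{-c_1(j-i)}$. Telescoping and expanding,
$$w(\omega)=\sum_{\mathcal L}\ \prod_ie^{F_{ii}}\prod_{(i,j)\in\mathcal L}(e^{\phi_{ij}}-1),$$
where $\mathcal L$ runs over sets of *links* $(i,j)$ with $0\le i<j<n$.

We regard the summands as weights of decorated bridges $(\omega,\mathcal L)$. Given $\omega$, the links are then independent, with probabilities $1-e^{-\phi_{ij}}$.

Let $T_k$ be the hitting time of row $k$. Call $0<k<n$ a *cut* if the walk does not go below row $k$ after $T_k$, and no link has $i<k\le j$. Since $F_{ij}$ depends only on rows $i,\dots,j$, the weights factorise at cuts.

Let $Q$ be the tilted measure on decorated bridges of any height without cuts, and let $\pi_n$ be its mass on $n$-bridges. Then
$$\sum_{n\ge0}u_nz^n=\Big(1-\sum_{n\ge1}\pi_nz^n\Big)^{-1}.$$
Since $c\le u_n\le1$, we get $\sum_n\pi_n=1$. It remains to prove the tail bound.

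**Height of a piece.** For each vertex $x$ and each $d\ge1$, toss an independent coin with success probability $1-\exp(-C_1e^{-c_1d})$. Let $R_x$ be the largest successful $d$, or $0$ if there is none. By the bound on $\phi_{ij}$, we can couple so that each link $(i,j)$ forces $R_x\ge j-i$ for some $x\in S(\omega)$ in row $j$.

Say that a step out of $x$, taken at or after time $T_k$, *spoils* $k$ if $x_2-R_x<k$. An unspoiled level is a cut. Let $\mathcal F_k$ be generated by the walk up to $T_k$ and the radii of the vertices it has left by then.

Given $\mathcal F_k$, the law of the continuation is proportional to $\hat\nu_r$ on admissible continuations, for an environment $r$ equal to $1$ in rows $\ge k$. By Lemmas 3–5, the normalising constant lies in $[c,C]$, and this law dominates $cP_{n-k}$.

Under $P_{n-k}$, the probability that $R_x\le x_2$ for all $x\in S(\omega)$ is at least $E_{n-k}\exp(-C\sum_jN_je^{-c_1j})$. By Jensen's inequality and Lemma 5, this is at least $c$. Therefore
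$$P_n(k\text{ is never spoiled}\mid\mathcal F_k)\ge c.\tag{3.3}$$

Given $\mathcal F_k$, Lemma 4 bounds the expected number of vertices of row $k+j$ visited from time $T_{k+d}$ on by
$$CG_dG_{j-d}G_{n-k-j}\le Ce^{-2\mu(d-j)_+}.$$
The radii in rows $\ge k$ are independent of $\mathcal F_k$ and of the walk. Any visit below row $k$ passes through row $k-1$. Hence
$$P_n(\text{a step at or after }T_{k+d}\text{ spoils }k\mid\mathcal F_k)\le C\sum_{j\ge-1}e^{-2\mu(d-j)_+-c_1j}\le Ce^{-cd}.\tag{3.4}$$

Let $k'$ be the least $l\le n$ such that $k$ is spoiled before $T_l$, with $k'=\infty$ if there is none. This is a stopping index for $(\mathcal F_l)$, and $k'>k$. By (3.3) and (3.4), there is $\eta>0$ such that
$$E_n[e^{\eta(k'-k)};\,k'<\infty\mid\mathcal F_k]\le1.$$
If the bridge has no cut, iterating $k\mapsto k'$ from $k=1$ reaches $n$. The resulting supermartingale gives $\pi_n\le P_n(\text{no cut})\le e^{-\eta(n-1)}$.

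**Width of a piece.** We have $\hat G(x)\le e^{\mu x_2-(m-|\lambda|)|x_1|}$. By Lemma 4, the $n$-bridges reaching $|x_1|\ge R$ have mass at most $Ce^{Cn-cR}$. Use this for $n\le\varepsilon R$, with $\varepsilon$ small, and use the bound on $\pi_n$ for larger $n$. ∎

### Proof of Theorem 1(i)

Let $(X,Y)$ be the displacement of a piece. The untilted weights do not depend on $\lambda$, and $Q$ has mass one for every $\lambda$. Hence, for $\lambda'$ near $\lambda$,
$$E_Q\exp\big((\lambda'-\lambda)X+(\mu(\lambda')-\mu(\lambda))Y\big)=1.$$
By Lemma 6 and the implicit function theorem, $\mu$ is analytic. Differentiating twice gives
$$v:=-\mu'(\lambda)=\frac{E_QX}{E_QY},\qquad D:=-\mu''(\lambda)=\frac{E_Q(X-vY)^2}{E_QY}.\tag{3.5}$$
Both $(0,1)$ and $(1,1)$ are possible displacements, so $D>0$.

Thus $\mu$ is even and strictly concave, with $\mu(0)=m$. So there is $\lambda_*\in(0,m)$ with $\mu(\lambda_*)=\lambda_*$, and diagonal symmetry gives $\mu'(\lambda_*)=-1$. The four rotations of the arc over $[-\lambda_*,\lambda_*]$ cover $\partial W$. ∎

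From now on $J=[-\lambda_*,\lambda_*]$, so that $v$ ranges over $[-1,1]$. The *rescaled trace* of an $n$-bridge is the set of points $\big(x_2/n,\ (x_1-vx_2)/\sqrt{Dn}\big)$ with $x\in\omega$.

**Lemma 7.** *Under both $P_n$ and $P_n^\Sigma$, the rescaled trace converges in law, in the Hausdorff metric, to the graph of standard Brownian motion on $[0,1]$. Moreover $\max_{x_2=n}\hat G(x)\to0$. Here $\lambda\in J$ may depend on $n$.*

*Proof.* For unconditioned independent pieces, the convergence follows from Donsker's theorem, the law of large numbers and (3.5). The uniform exponential tails allow $\lambda$ to vary.

Since $u_n\ge c$, with $P_n$-probability $1-o(1)$ all pieces have diameter at most $n^{1/8}$. Portions of height $O(n^{1/4})$ are then negligible on the scale $\sqrt n$.

The renewal theorem gives $u_n\to1/E_QY$, uniformly because the tails are uniform and $\pi_1\ge c$. Let $k$ be the first renewal level at or above $n-n^{1/4}$. Under $P_n$, the pieces up to $k$ have density $u_{n-k}/u_n$ with respect to the unconditioned law (zero if $k>n$). This density tends to $1$ in probability, which proves the claim for $P_n$.

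Next, $P_n^\Sigma=(u_n/g_n)e^\Psi P_n$ and $E_n^\Sigma\Psi\le C$. So events of vanishing $P_n$-probability have vanishing $P_n^\Sigma$-probability, also on the decorated space.

Let $\Psi'$ be $\Psi$ computed after resetting $r^\omega$ to $1$ in the rows with $d_j\ge n^{1/4}$. By Lemma 3,
$$0\le\Psi-\Psi'\le C\sum_{j:\,d_j\ge n^{1/4}}N_je^{-cd_j}.$$
By Lemma 5, $P_n^\Sigma$ is therefore within $o(1)$ in total variation of the measure $(u_n/g_n)e^{\Psi'}P_n$.

Under the latter measure, condition on the portions before the first cut above $n^{1/4}$ and after the last cut below $n-n^{1/4}$. These portions determine $\Psi'$, and with high probability they are negligible. The middle portion has law $P_{n'}$ with $n'\sim n$. This proves the claim for $P_n^\Sigma$.

Finally, (3.1) gives $\max_{x_2=n+1}\hat G(x)\le C\max_yP_n^\Sigma(\omega\text{ ends at }y)$. This tends to $0$ because the rescaled endpoint has a Gaussian limit. ∎

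## 4. Several steps

For a multiset $A$ in row $0$, let
$$H_n(A)=\sum_{B\subset\text{row }n}\hat K_{\Sigma_n}(A,B).$$
By Lemmas 4 and 5, there is $C_2\geq 1$ such that $H_n(A)\le C_2^{|A|}$ for all $n$ and $A$. In particular $g_n\le C_2$.

Let $p_T(z)$ be the probability that independent standard Brownian motions $\xi_j$, started from $z_1\le\dots\le z_N$, satisfy $\xi_1\le\dots\le\xi_N$ on $[0,T]$.

**Proposition 8.** *Fix $N$. Suppose the abscissae $a_1\le\dots\le a_N$ of $A=A_n$ satisfy $a_j/\sqrt{Dn}\to z_j$. Then*
$$\limsup_{n\to\infty}H_n(A)\le C_2^N\,p_1(z).$$

*Proof.* Fix a finite set $\Pi\subset(0,1)\times\mathbb R$ and a large integer $\ell$. For each $(\theta,y)\in\Pi$, remove from $\Sigma_n$ a slit of $\ell$ vertices in row $\lfloor\theta n\rfloor$, starting at abscissa $\lfloor v\theta n+y\sqrt{Dn}\rfloor$. Call the resulting set $V$, and define $H^V(A)$ using $V$ in place of $\Sigma_n$.

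**Step 1: the walks do not feel the slits.** In any environment, the bridges from $a_j$ that visit a given $x$ have tilted mass at most $C\hat G(x-a_j)$. By Lemma 7, those coming within a fixed distance $R$ of a slit have mass $o(1)$. For tuples avoiding the slits, $w_\Sigma\le w_V$. Hence
$$H_n(A)\le H^V(A)+o(1).\tag{4.1}$$
For a single bridge staying at distance at least $R$ from the slits, Lemma 3 gives $0\le\log(w_V/w_\Sigma)\le C\ell|\Pi|e^{-cR}$. Let $n\to\infty$ and then $R\to\infty$. We find that, on bridges from $a_j$,
$$\|\hat\nu_V-\hat\nu_\Sigma\|_{\rm TV}\to0.\tag{4.2}$$

**Step 2: sourceless currents rarely change slit heights.** Take a random sourceless current in any finitely supported environment $r\le1_V$. For a slit in row $k$, let $\Phi$ and $\Phi'$ be the net fluxes from row $k$ to row $k+1$ on its left and on its right. Then $\Phi+\Phi'=0$.

For distinct edges, (2.1) gives
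$$E\big[(\mathbf n_{xy}-\mathbf n_{yx})(\mathbf n_{x'y'}-\mathbf n_{y'x'})\big]=\tfrac{\beta^2}{2}\sqrt{r_xr_yr_{x'}r_{y'}}\,\big(\Delta(xy,x'y')-\Delta(xy,y'x')\big).$$
Summing over the two sides of the slit and using (2.4),
$$P(\Phi\ne0)\le E\Phi^2=-E\Phi\Phi'\le Ce^{-c\ell}.$$
So all slit heights vanish, except with probability at most $\varepsilon_\ell:=C|\Pi|e^{-c\ell}$.

**Step 3: separating the steps.** Truncate $V$ to a wide finite rectangle $V'$. By Step 2,
$$\chi:=Z(V')/\mathcal Z(0)\le(1-\varepsilon_\ell)^{-1}.$$
For $\eta\in\mathbb Z^\Pi$, let $M_j(\eta)$ be the contribution to $H^{V'}(\{a_j\})$ of the currents with slit heights $\eta$.

Let $\zeta$ have the boundary values given by $(A,B^\downarrow)$ and arbitrary slit heights. Order $B$ as $b_1\le\dots\le b_N$. Use (2.7) repeatedly to split $\zeta$ into the layers
$$\zeta\wedge0,\qquad 1_{\{\zeta\ge j\}}\quad(1\le j\le N),\qquad(\zeta-N)_+.$$
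These layers determine $\zeta$. Layer $j$ has the boundary values of the single pair $(a_j,b_j^\downarrow)$, and its slit heights $\eta_j$ are nonincreasing in $j$.

The two outer layers have zero boundary values, so summing over each costs at most a factor $\chi$. Converting between the normalisations $\mathcal Z(0)$ and $Z(V')$ costs $\chi^{N-1}$. Using (2.5) and $B!\ge1$, we obtain
$$H^{V'}(A)\le\chi^{N+1}\sum_{\eta_1\ge\dots\ge\eta_N}\ \prod_{j=1}^NM_j(\eta_j).\tag{4.3}$$

By (2.2), a current counted by $M_j$ is a bridge with measure $\hat\nu_{V'}$ plus a sourceless current in the remaining environment. By Step 2, its slit heights equal the fluxes of the bridge alone, except with conditional probability at most $\varepsilon_\ell$.

Now let $V'\uparrow V$ and then $n\to\infty$. A bridge has net flux one between consecutive rows. By (4.2) and Lemma 7, its fluxes to the left of the slits converge jointly in law to $(1_{\{\xi_j(\theta)<y\}})_{(\theta,y)\in\Pi}$. Letting $\ell\to\infty$, (4.1) and (4.3) give
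$$\limsup_nH_n(A)\le C_2^N\,P\big(1_{\{\xi_j(\theta)<y\}}\text{ is nonincreasing in }j\text{ for all }(\theta,y)\in\Pi\big).$$
As $\Pi$ increases to a dense set, this probability decreases to $p_1(z)$. ∎

We recall the Karlin–McGregor formula [KM]. Take $N$ ordered Brownian motions, killed when they collide or leave an interval $I$ of length $l$. Their transition density is $k_T(z,z')=\det[p^I_T(z_i,z'_j)]$, where $p^I$ is the Dirichlet heat kernel of $I$. The associated semigroup is self-adjoint. Its ground state is simple and positive, with energy
$$\mathcal E_N(l)=\frac{\pi^2}{2l^2}\sum_{j=1}^Nj^2\ \ge\ \frac{\gamma N^3}{l^2}\ \ge\ \gamma(3N-2l).\tag{4.4}$$
The last inequality is the tangent-line bound at $l=N$.

**Lemma 9.** *For $T\ge2$ and $N\ge N_0(T)$, with an absolute constant $C$,*
$$p_T(z)\le C^N\exp\big(-\gamma T[3N-2(z_N-z_1)]\big).$$

*Proof.* We may assume the $z_j$ are distinct, since otherwise $p_T(z)=0$. Take $I=(z_1-N/T,\ z_N+N/T)$, of length $l$. The probability that some motion leaves $I$ by time $T$ is at most $2Ne^{-N^2/(2T^3)}$. This is at most $e^{-3\gamma TN}$ for large $N$.

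The set of ordered configurations in $I$ has volume $l^N/N!\le e^l$. By Hadamard's inequality, $\|k_1(z,\cdot)\|_2^2=k_2(z,z)\le1$. Cauchy–Schwarz and (4.4) give
$$\int k_T(z,z')\,dz'\le e^{l/2-\gamma(T-1)(3N-2l)}\le e^{7\gamma N-\gamma T[3N-2(z_N-z_1)]}.\qquad∎$$

We now remove the restriction to a fixed number of steps.

**Proposition 10.** *There is a constant $C_3$ with the following property. Let $T\ge2$, let $\alpha>0$ be small enough depending on $T$, and put $n=\lfloor T/(D\alpha^2)\rfloor$. Then for all $\lambda\in J$ and all finite multisets $A$ in row $0$,*
$$H_n(A)\le C_T\,C_3^{|A|}\exp\big(-\gamma T[3|A|-2\alpha\operatorname{diam}A]\big),$$
*where $C_T$ depends only on $T$.*

*Proof.* Let $N=N_0(T)$ and $C_3=2CC_2$, with $C\geq 1$ from Lemma 9. We first prove the bound for $|A|=N$, without the factor $C_T$.

If $\alpha\operatorname{diam}A\ge2N$, it follows from $H_n(A)\le C_2^N$. Otherwise, suppose it fails along a sequence $\alpha\to0$. Translate so that $a_1=0$, and pass to a subsequence with $\alpha a_j\to z_j$. Proposition 8 and Brownian scaling give $\limsup H_n(A)\le C_2^Np_T(z)$. This contradicts Lemma 9.

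Split a general $A$ into consecutive groups $A_i$ of size $N$, with one possibly smaller remainder. Split $B$ in the same way. By (2.7) without slits, (2.5), and $B!\ge\prod_iB_i!$, we have
$$H_n(A)\le\prod_iH_n(A_i).$$
The diameters of the groups sum to at most $\operatorname{diam}A$. For the remainder use $H_n(A_i)\le C_2^{|A_i|}$, which costs at most the factor $C_T=e^{3\gamma TN}$. ∎

## 5. Proof of Theorem 1(ii)

By symmetry we may write $s=\alpha(1,-v)$ with $\alpha>0$ and $|v|\le1$. Choose $\lambda\in J$ with $-\mu'(\lambda)=v$. Then $(v,1)$ is an outer normal to $W$ at $t$, and the curvature there is $D(1+v^2)^{-3/2}$. Using the symmetry under rotation by a right angle,
$$\tau(s)=\alpha\,t\cdot(v,1),\qquad \kappa(s/|s|)\,|s|^3=D\alpha^3.$$
Put $\mathcal R(s)=f(s)-f(0)-\tau(s)$. We must show that $\mathcal R(s)/(D\alpha^3)\to\gamma$ as $\alpha\to0$, uniformly in $v$. By continuity of $f$, it suffices to treat rational $s$.

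### 5.1 Passing to parallelograms

For an integer $L$, let $\mathcal S=\{x:\frac12<s\cdot x<L+\frac12\}$. Let $\mathcal S[i,j)$ be its part in rows $i,\dots,j-1$.

Consider the divergence-free flow whose height function is $\lfloor s\cdot F\rfloor$. For small $\alpha$, it vanishes on the edges joining $\mathcal S$ to its complement. It enters $\mathcal S[0,M)$ at $L$ points $A=\{a_j\}$ of row $0$, and exits to $L$ points $B=\{b_j\}$ of row $M$. These satisfy $|s\cdot a_j-j|\le\alpha$ and $|s\cdot b_j-j|\le\alpha$. We claim that
$$\mathcal R(s)=-\lim_{L,M\to\infty}\frac{\alpha}{LM}\log\hat K_{\mathcal S[0,M)}(A,B).\tag{5.1}$$

For finite $V$, let $Z_V^s=Z^q(V)$, where $q$ is the divergence of this flow restricted to the edges of $V$. For squares, this is $Z_n^s$. If the sets $V_i\subset V$ are disjoint, freezing the flow on the $E$ edges of $V$ that lie in no $V_i$ gives
$$Z_V^s\ge c^E\prod_iZ_{V_i}^s.$$
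The flow is periodic, since $s$ is rational. Pack large parallelograms with period translates of a square, and large squares with period translates of a parallelogram. It follows that $-|V|^{-1}\log Z_V^s\to f(s)$ along parallelograms, and likewise for the zero flow.

Now (5.1) follows from (2.5), because $|\mathcal S[0,M)|\sim LM/\alpha$ and $t\cdot(B-A)=LM\,t\cdot(v,1)+O(L)$.

In both bounds below, $T$ is fixed, $\alpha$ is small, and $n=\lfloor T/(D\alpha^2)\rfloor$.

### 5.2 Lower bound

Define
$$\Gamma(i,j)=\max_{A'}\sum_{B'\subset\text{row }j}\hat K_{\mathcal S[i,j)}(A',B'),$$
with the maximum over multisets of size $L$ in row $i$ of $\mathcal S$. These have diameter at most $L/\alpha$. By Ginibre's inequality and Proposition 10,
$$\Gamma(i,i+n)\le C_TC_3^Le^{-\gamma TL}.$$

Let $i<k<j-1$. Apply (2.6) from below row $k$ and then from above it, and use (2.5). This gives
$$K_{\mathcal S[i,j)}(A',B')\le\sum_{E,E'}K_{\mathcal S[i,k)}(A',E)\,\frac{(\beta/2)^L}{E'!}\,\langle\sigma^{E-E'}\rangle_{\mathbb Z^2}\,K_{\mathcal S[k+1,j)}(E'^{\uparrow},B'),$$
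where $E,E'$ are multisets in row $k$ with $E'^\uparrow\subset\mathcal S$. By (2.3),
$$\sum_{E'}\frac{e^{t\cdot(E'-E)}}{E'!}\langle\sigma^{E-E'}\rangle_{\mathbb Z^2}\le G_0^L.$$
Hence $\Gamma(i,j)\le C^L\,\Gamma(i,k)\,\Gamma(k+1,j)$.

Taking $M=k(n+1)-1$ and iterating, we get
$$\hat K_{\mathcal S[0,M)}(A,B)\le\big(C_TC^Le^{-\gamma TL}\big)^k,$$
with $C$ independent of $T$. By (5.1), $\mathcal R(s)\ge\alpha(\gamma T-\log C)/(n+1)$. Let $\alpha\to0$ and then $T\to\infty$. Uniformly in $v$,
$$\liminf_{\alpha\to0}\frac{\mathcal R(s)}{D\alpha^3}\ge\gamma.$$

### 5.3 Upper bound

Fix $N$. Let $I=(\frac12,N+\frac12)$ and $\mathcal B=\prod_{j=1}^N(j-\frac14,j+\frac14)$. The Karlin–McGregor ground state is positive on $\overline{\mathcal B}$. So for all large $T$,
$$\inf_{z\in\overline{\mathcal B}}\int_{\mathcal B}k_T(z,z')\,dz'\ge c_Ne^{-T\mathcal E_N(N)},$$
with $c_N>0$ independent of $T$.

Measure horizontal position by the coordinate $s\cdot x$. Consider $N$ bridges of height $n$ whose starting positions form a point of $\mathcal B$. Call the tuple *good* if the bridges are disjoint, stay in $I$, and have final positions in $\mathcal B$.

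For the limiting Brownian paths this is an open condition. So Lemma 7, the bound $u_n\ge c$ and compactness of $\overline{\mathcal B}$ show that, for small $\alpha$, the good tuples have $\hat\nu^{\otimes N}$-mass at least
$$c_N'e^{-T\mathcal E_N(N)}.$$
This is uniform in the starting positions and in $v$, and $c'_N$ does not depend on $T$.

Let $N$ divide $L$, and let $M=kn+1$. Divide $\mathcal S$ into $L/N$ parallel strips, corresponding to the intervals $I,I+N,I+2N,\dots$. In each strip, concatenate $k$ good tuples, starting from the points of $A$. In the last row, join the $j$-th walk to $b_j$ by a horizontal segment and one upward step. Each such joining has mass at least some $c(s)>0$.

All these bridges have disjoint sets $S(\omega)$ contained in $\mathcal S[0,M)$, and their concatenation determines them. Lemma 3 therefore gives
$$\hat K_{\mathcal S[0,M)}(A,B)\ge c(s)^L\big(c_N'e^{-T\mathcal E_N(N)}\big)^{kL/N}.$$
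By (5.1), $\mathcal R(s)\le\alpha\,(T\mathcal E_N(N)-\log c_N')/(Nn)$. Let $\alpha\to0$ and then $T\to\infty$. Uniformly in $v$,
$$\limsup_{\alpha\to0}\frac{\mathcal R(s)}{D\alpha^3}\le\frac{\mathcal E_N(N)}N=\frac{\pi^2}{2N^3}\sum_{j=1}^Nj^2.$$
The right side tends to $\gamma$ as $N\to\infty$. This completes the proof of Theorem 1. ∎

### 5.4 Proof of Corollary 2

By convexity, $\mathcal R(s)/|s|$ is nondecreasing along rays. Theorem 1 therefore gives $\mathcal R(s)\ge c\min(|s|^3,|s|)$ on $\mathbb R^2$. Hence $f^*=0$ on $W$. Outside $W$ we have $f^*>0$, because $\mathcal R(s)=o(|s|)$.

For $p\in\partial W$ with outer normal $\mathbf u$,
$$f^*(p+\delta\mathbf u)=\sup_s\big[\delta\,\mathbf u\cdot s-(\tau(s)-p\cdot s)-\mathcal R(s)\big].$$
The term $\tau(s)-p\cdot s$ is nonnegative and vanishes only on the ray through $\mathbf u$. So the bracket can be positive only if $|s|=O(\sqrt\delta)$ and $s/|s|=\mathbf u+o(1)$. Theorem 1 now gives
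$$f^*(p+\delta\mathbf u)\sim\sup_{y>0}\big[\delta y-\gamma\kappa(\mathbf u)y^3\big]=\frac{2\sqrt2}{3\pi\sqrt{\kappa(\mathbf u)}}\,\delta^{3/2}.\qquad∎$$
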